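\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Mm}{\mathcal{M}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\begin{abstract}
We prove that a closed $n$-dimensional Riemannian manifold with $\Ric\geq-(n-1)$, volume at least $v$ and diameter at most $D$ has a closed geodesic of length at most $20nD\,V_n(6D)/v$, where $V_n(r)$ is the volume of a hyperbolic ball of radius $r$. This contains the theorem of N.~Wu and Z.~Zhu on four-manifolds with $|\Ric|\leq 3$.

The proof is elementary. Curvature enters only through Bishop's inequality, which we use to count the locally shortest geodesics between two points.
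\end{abstract}

\title{Length of a shortest closed geodesic under a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Our main result is the following estimate. Throughout, manifolds are connected, closed geodesics are non-constant, and $V_n(r)$ is the volume of a ball of radius $r$ in the hyperbolic $n$-space of curvature $-1$.

\begin{theorem}\label{main}
Let $M$ be a closed Riemannian manifold of dimension $n\geq2$ with $\Ric\geq-(n-1)$, $\vol(M)\geq v>0$ and $\diam(M)\leq D$. Then $M$ has a closed geodesic of length at most
$$20\,nD\,\frac{V_n(6D)}{v}.$$
\end{theorem}

We write $\Mm(n,v,D)$ for the class of manifolds in this theorem, and we put
$$N=\lfloor V_n(6D)/v\rfloor .$$
If the class is not empty, then $v\leq V_n(D)$ by volume comparison, so $N\geq1$.

Since $V_4(r)=2\pi^2\int_0^r\sinh^3t\,dt\leq \pi^2e^{3r}/12$, the case $n=4$ gives the main theorem of Wu and Zhu \cite[Theorem~1.1]{WZ}, now with an explicit function.

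\begin{corollary}\label{four}
A closed simply-connected Riemannian $4$-manifold with $|\Ric|\leq3$, $\vol(M)>v>0$ and $\diam(M)\leq D$ has a closed geodesic of length at most $F(v,D)=66\,De^{18D}/v$.
\end{corollary}

\begin{remark}
Theorem~\ref{main} also contains the other bounds for closed geodesics in \cite{WZ}: the explicit ones, which involve $\varepsilon$-regularity constants or an Einstein metric, and the $n$-dimensional one, which assumes a bound on $\int_M|R|^{n/2}$.
\end{remark}

Every closed Riemannian manifold has a closed geodesic, by a theorem of L.~Lusternik and A.~Fet. M.~Gromov \cite{G83} asked for a bound on its length in terms of the volume, and the same problem is open to study with the diameter in place of the volume. C.~Croke \cite{Cr} obtained both kinds of bound on $2$-spheres. In higher dimensions, R.~Rotman \cite{R00} and A.~Nabutovsky and Rotman \cite{NR03} treated manifolds with bounded diameter and with lower bounds on volume and sectional curvature. The case $\Ric\geq n-1$, where long geodesics have large index, is due to Rotman \cite{R22}, with a better constant by H.-B.~Rademacher \cite{Ra}. The proof of Wu and Zhu starts from the bubble tree decomposition of J.~Cheeger and A.~Naber \cite{CN}, and from it builds a covering of $M$ by a bounded number of sets in which loops contract in a controlled way. Zhu \cite{Z} later extended that argument to all manifolds with such a covering. We know of no earlier bound under the hypotheses of Theorem~\ref{main}.

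As in these papers, the quantity to be estimated is the width of a homotopy.

\begin{definition}
A \emph{contraction} of a curve $c:[0,1]\to M$ to a point $p$ is a continuous map $H:[0,1]^2\to M$ with $H(t,0)=c(t)$ and $H(t,1)=p$. The endpoints of $c$ may move. The \emph{width} of $H$ is the supremum over $t$ of the lengths of the curves $H(t,\cdot)$.
\end{definition}

\begin{theorem}\label{width}
Suppose that $M\in\Mm(n,v,D)$ has no closed geodesic of length $\leq3D$, and let $p\in M$. Then every curve in $M$ has a contraction to $p$ of width at most $(6N+3)D$. A closed curve has such a contraction through closed curves.
\end{theorem}

This is the counterpart of \cite[Theorem~1.11B]{WZ}. Wu and Zhu also prove a non-explicit width bound in dimension four with no assumption on closed geodesics. We neither use nor reprove that statement.

Here is the idea of the proof. Birkhoff curve shortening contracts a short loop through short closed curves, but it may drag the base point a long way. The known remedy is to sort the intermediate curves into a bounded number of classes and to skip repetitions. It goes back to \cite{R00} and is used in \cite{WZ,Z,BCRS}. There the classes come from a covering of $M$ by controlled contractible sets, and this is why the local geometry of $M$ has to be understood.

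We use no such covering. We put two loops in the same class when they are homotopic through short loops. After the endpoint is moved to a suitable point $q$, each class contains a geodesic from $p$ to $q$ without conjugate points. Bishop's inequality holds along these geodesics whether or not they are minimizing, and it shows that there are at most $N$ of them.

Counting geodesics by integrating the Jacobian of the exponential map is an old device, see M.~Berger and R.~Bott \cite{BB}. Our count is also an analogue, for homotopies of bounded length, of M.~Anderson's volume bound \cite{A} for the number of short elements of $\pi_1(M)$. The passage from short contractions of loops to short spheres in the loop space is due to Nabutovsky and Rotman \cite{NR03,NR13}, and has a precursor in \cite{G78}. We do not quote their theorem. Instead we prove the version that we need by a direct formula, which glues local contractions with a partition of unity as in the theory of Lusternik--Schnirelmann category \cite{S}.

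\subsection{Structure of this paper}
Section~\ref{sec2} counts the classes of short loops; it is the only place where curvature is used. Section~\ref{sec3} turns a free contraction of a short loop into one that fixes the base point. Section~\ref{sec4} contains the proofs of Theorems~\ref{width} and~\ref{main}.

\section{Volume comparison and the number of short loops}\label{sec2}

Fix $M\in\Mm(n,v,D)$ and $p\in M$. Curves are continuous maps $[0,1]\to M$, and spaces of curves carry the uniform topology. We write $\alpha*\beta$ for $\alpha$ followed by $\beta$, and $\bar\alpha$ for $\alpha$ reversed. The constant loop at $p$ is also denoted by $p$.

Let $\iota$ be the injectivity radius of $M$, so that $0<\iota\leq D$. No lower bound on $\iota$ will be needed. If $d(x,y)<\iota$, then $[x,y]$ denotes the minimizing geodesic from $x$ to $y$. It depends continuously on $(x,y)$ and is shorter than $D$.

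\begin{definition}
We write $\alpha\sim_L\beta$ if $\alpha$ and $\beta$ are homotopic with fixed endpoints through curves of length $\leq L$.
\end{definition}

This is an equivalence relation on curves of length $\leq L$. A monotone reparametrization, or the cancellation of a subarc $\bar\beta*\beta$, can be carried out by a homotopy that does not increase length. We use both moves freely.

The geometric input is Bishop's inequality in its pointwise form \cite[Theorem~III.4.3]{Ch}: if $\Ric\geq-(n-1)$, $u\in T_pM$, and the geodesic $t\mapsto\exp_p(tu)$, $0\leq t\leq1$, has no point conjugate to $p$, then
\begin{equation}\label{bishop}
|\det d_u\exp_p|\leq\left(\frac{\sinh|u|}{|u|}\right)^{n-1}.
\end{equation}
This is a statement about Jacobi fields along one geodesic, and it remains valid beyond the cut locus.

\begin{lemma}\label{count}
For every $L>0$ there is a point $q\in M$ such that the curves from $p$ to $q$ of length $<L$ fall into at most $V_n(L)/v$ classes under $\sim_L$.
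\end{lemma}

\begin{proof}
Let $U\subset T_pM$ be the open set of vectors $u$ such that $|u|<L$ and $d_{tu}\exp_p$ is invertible for all $t\in[0,1]$. Let $\nu(q)$ be the number of $u\in U$ with $\exp_p(u)=q$. By the area formula and \eqref{bishop},
$$\int_M\nu(q)\,dq=\int_U|\det d_u\exp_p|\,du\leq V_n(L).$$
Hence $\nu\leq V_n(L)/v$ on a set of positive measure. By Sard's theorem this set contains a regular value $q\neq p$ of $\exp_p$. It remains to show that each class contains a geodesic whose initial velocity lies in $U$.

Let $\alpha$ be a curve from $p$ to $q$ of length $<L$, parametrized with constant speed. Choose an integer $k$ with $L/\sqrt k<\iota$. Consider the finite-dimensional manifold $B$ of broken geodesics with vertices $p=x_0,x_1,\dots,x_k=q$ and energy
$$E=k\sum_{i=0}^{k-1} d(x_i,x_{i+1})^2<L^2.$$
All curves in $B$ are shorter than $L$. The broken geodesic with vertices $\alpha(i/k)$ lies in $B$, and $\alpha$ can be deformed to it without increasing length.

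The sets $\{E\leq a\}$ with $a<L^2$ are compact. So $E$ attains a minimum on the component of $B$ that contains this broken geodesic. A minimum point is a smooth geodesic $\gamma$ of index zero \cite[Theorem~16.2]{Mi}, and $\alpha\sim_L\gamma$. By the Morse index theorem \cite[Theorem~15.1]{Mi}, no interior point of $\gamma$ is conjugate to $p$. Neither is the endpoint, since $q$ is a regular value. Thus $\gamma'(0)\in U$.
\end{proof}

\begin{corollary}\label{loops}
The loops based at $p$ of length $<5D$ fall into at most $N$ classes under $\sim_{7D}$.
\end{corollary}

\begin{proof}
Take $q$ from Lemma~\ref{count} with $L=6D$, and let $e$ be a minimizing geodesic from $p$ to $q$. If $\alpha$ is a loop of length $<5D$, then $\alpha*e$ has length $<6D$. If two such loops satisfy $\alpha*e\sim_{6D}\beta*e$, then
$$\alpha\sim_{7D}\alpha*e*\bar e\sim_{7D}\beta*e*\bar e\sim_{7D}\beta.\qedhere$$
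\end{proof}

\section{Curve shortening and contractions with a fixed base point}\label{sec3}

Let $\Omega_pM$ be the space of loops based at $p$. We need the two classical consequences of Birkhoff curve shortening that make up the Lusternik--Fet theorem; see \cite{K,Cr}.

\begin{theorem}[Birkhoff, Lusternik--Fet]\label{LF}
Let $M$ be a closed Riemannian manifold with no closed geodesic of length $\leq L$.
\begin{itemize}
\item[(a)] Every closed curve $\gamma$ of length $\leq L$ is freely homotopic to a point through closed curves no longer than $\gamma$.
\item[(b)] For $m\geq1$, every map $S^m\to\Omega_pM$ whose loops all have length $\leq L$ is null-homotopic.
\end{itemize}
\end{theorem}

We recall how this form is obtained. A compact family of closed curves can be deformed to a family of inscribed geodesic polygons without increasing length. If the lengths are at most $L$, curve shortening then deforms it to a family of point curves. This gives (a). In (b), the final family is a map $S^m\to M$, and following the base points during the deformation shows that it is null-homotopic. So the original map is null-homotopic in the free loop space $\Lambda M$. Finally, $\pi_m(\Omega_pM)\to\pi_m(\Lambda M)$ is injective, because the evaluation fibration $\Lambda M\to M$ has a section.

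The next lemma combines (a) with the count of Section~\ref{sec2}.

\begin{lemma}\label{based}
Suppose that $M\in\Mm(n,v,D)$ has no closed geodesic of length $\leq3D$. Then every loop $\gamma$ based at $p$ of length $<3D$ satisfies $\gamma\sim_{(6N+1)D}p$.
\end{lemma}

\begin{proof}
For a loop $\alpha$ at $p$ of length $<5D$, let $h(\alpha)$ be the least integer $h\geq7$ such that $\alpha\sim_{hD}p$, or $\infty$ if there is none. The function $h$ is constant on each class of $\sim_{7D}$. By Corollary~\ref{loops}, it takes at most $N$ values.

By Theorem~\ref{LF}(a), there is a free homotopy $\gamma_t$, $0\leq t\leq 1$, from $\gamma_0=\gamma$ to a point curve $\gamma_1$, through closed curves of length $<3D$. Put $y(t)=\gamma_t(0)$. Choose $0=t_0<\dots<t_k=1$ so that $d(y(t_i),y(t))<\iota$ for $t\in[t_i,t_{i+1}]$. Let $e_i$ be a minimizing geodesic from $p$ to $y(t_i)$, and set
$$\alpha_i=e_i*\gamma_{t_i}*\bar e_i .$$
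These are loops at $p$ of length $<5D$. The loop $\alpha_0$ is a reparametrization of $\gamma$. The loop $\alpha_k$ is a reparametrization of $e_k*\bar e_k$, so $h(\alpha_k)=7$. We claim that
\begin{equation}\label{step}
h(\alpha_i)\leq h(\alpha_{i+1})+6 .
\end{equation}

Let $s_t=[y(t_i),y(t)]$ for $t\in[t_i,t_{i+1}]$, and let $s=s_{t_{i+1}}$. The loops $e_i*s_t*\gamma_t*\bar s_t*\bar e_i$ have length $\leq7D$, so
$$\alpha_i\sim_{7D}e_i*s*\gamma_{t_{i+1}}*\bar s*\bar e_i .$$
Inserting $\bar e_{i+1}*e_{i+1}$ on both sides of $\gamma_{t_{i+1}}$ gives
$$\alpha_i\sim_{11D}\beta*\alpha_{i+1}*\bar\beta,\qquad\text{where }\beta=e_i*s*\bar e_{i+1}$$
is a loop at $p$ of length $\leq3D$. Now contract $\alpha_{i+1}$ while leaving $\beta$ and $\bar\beta$ in place, and then cancel $\beta*\bar\beta$. This passes through loops of length $\leq(h(\alpha_{i+1})+6)D$. Since $h(\alpha_{i+1})+6\geq11$, the claim follows.

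The sequence $h(\alpha_k),h(\alpha_{k-1}),\dots,h(\alpha_0)$ starts at $7$ and takes at most $N$ values. It therefore exceeds its previous maximum at most $N-1$ times, and by \eqref{step} it does so by at most $6$ each time. Hence $h(\gamma)\leq7+6(N-1)=6N+1$.
\end{proof}

\section{Width estimates and the proof of the main theorem}\label{sec4}

We first pass from short loops to arbitrary curves.

\begin{proof}[Proof of Theorem~\ref{width}]
Let $c$ be a curve. Choose $0=t_0<\dots<t_k=1$ so that each set $c([t_i,t_{i+1}])$ has diameter $<\iota/2$. Let $s_i=[c(t_i),c(t_{i+1})]$, and let $e_i$ be a minimizing geodesic from $p$ to $c(t_i)$. If $c$ is closed, take $e_k=e_0$. The loop $e_i*s_i*\bar e_{i+1}$ has length $<3D$, so Lemma~\ref{based} gives
$$e_i*s_i\ \sim_{4D}\ (e_i*s_i*\bar e_{i+1})*e_{i+1}\ \sim_{(6N+2)D}\ e_{i+1}.$$

Define a continuous family $\sigma_t$ of curves starting at $p$, with $\sigma_{t_i}=e_i$, as follows. As $t$ runs through $[t_i,t_{i+1}]$, first prolong $e_i$ along $s_i$ until it becomes $e_i*s_i$, and then follow the above homotopy to $e_{i+1}$. Each $\sigma_t$ has length $\leq(6N+2)D$. Its endpoint lies on $s_i$, so $d(c(t),\sigma_t(1))<\iota$. Therefore
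$$H(t,\cdot)=[c(t),\sigma_t(1)]*\bar\sigma_t$$
is a contraction of $c$ to $p$ of width $\leq(6N+3)D$. If $c$ is closed, then $H(0,\cdot)=H(1,\cdot)$.
\end{proof}

The contraction just constructed need not depend continuously on $c$. The following version of the Nabutovsky--Rotman theorem shows that this does not matter. We cut each loop of a family into at most $m+1$ arcs and push each arc to $p$ by its own contraction. Only the tracks of the endpoints of the arcs then contribute to the length.

\begin{lemma}\label{spheres}
Suppose that every curve in $M$ has a contraction to $p$ of width $\leq W$. Then every map $f:S^m\to\Omega_pM$ is homotopic to a map whose loops all have length $\leq2(m+1)(W+D)$.
\end{lemma}

\begin{proof}
Write $f(x,t)$ for $f(x)(t)$. Triangulate $S^m$ so finely that $d(f(x,t),f(x',t))<\iota$ for all $t$ whenever $x$ and $x'$ lie in a common simplex. Let $x_1,\dots,x_J$ be the vertices, $Z_1,\dots,Z_J$ their closed stars, and $b_1,\dots,b_J:S^m\to[0,1]$ the barycentric coordinates. At each point, at most $m+1$ of the $b_j$ are non-zero.

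Let $H_j$ be a contraction of $f(x_j)$ to $p$ of width $\leq W$. For $x\in Z_j$, put
$$H_{j,x}(t,\cdot)=[f(x,t),f(x_j,t)]*H_j(t,\cdot).$$
This is a contraction of $f(x)$ to $p$ of width $\leq W+D$, and it depends continuously on $x\in Z_j$.

Next define continuous functions on $S^m$ by
$$\rho_j=\min\{1,(m+2)b_j\},\qquad \mu_j=\max\{0,(m+2)b_j-1\},\qquad \tau_j=\frac{\mu_1+\dots+\mu_j}{\mu_1+\dots+\mu_J}.$$
The denominator is positive, because at each point some $b_j$ is at least $1/(m+1)$. We have $0=\tau_0\leq\tau_1\leq\dots\leq\tau_J=1$, and at each point of $S^m$:
\begin{enumerate}
\item if $b_j=0$, then $\rho_j=0$ and $\tau_{j-1}=\tau_j$;
\item if $\tau_{j-1}<\tau_j$, then $\rho_j=1$.
\end{enumerate}

For $x\in Z_j$ and $s\in[0,1]$, let $A_j(x,s)$ be the image under $H_{j,x}$ of the polygonal path
$$(\tau_{j-1},0)\longrightarrow(\tau_{j-1},s\rho_j)\longrightarrow(\tau_j,s\rho_j)\longrightarrow(\tau_j,0)$$
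in $[0,1]^2$. Here the functions are evaluated at $x$, and each side is traversed linearly in time $1/3$. If $b_j(x)=0$, let $A_j(x,s)$ be the constant curve at $f(x,\tau_j(x))$. By (1), the two definitions agree where both apply. The closed sets $Z_j$ and $\{b_j=0\}$ cover $S^m$, so $A_j$ is continuous on $S^m\times[0,1]$.

The curve $A_j(x,s)$ goes from $f(x,\tau_{j-1}(x))$ to $f(x,\tau_j(x))$. Hence
$$f_s(x)=A_1(x,s)*\dots*A_J(x,s)$$
defines a homotopy of maps $S^m\to\Omega_pM$. We have $f_0(x)=f(x)\circ\theta_x$, where $\theta_x:[0,1]\to[0,1]$ fixes the endpoints and depends continuously on $x$. Linear interpolation between $\theta_x$ and the identity shows that $f_0$ is homotopic to $f$.

It remains to estimate the length of $f_1(x)$. The middle part of $A_j(x,1)$ is constant: either $\tau_{j-1}=\tau_j$, or by (2) this part lies in $H_{j,x}([0,1]\times\{1\})=\{p\}$. Each of the other two parts has length $\leq W+D$. Moreover, $A_j(x,1)$ is constant unless $b_j(x)>0$, which happens for at most $m+1$ indices. So $f_1(x)$ has length $\leq2(m+1)(W+D)$.
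\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $M$ has no closed geodesic of length $\leq20nND$. In particular it has none of length $\leq3D$. By Theorem~\ref{width}, $M$ is simply-connected, and the hypothesis of Lemma~\ref{spheres} holds with $W=(6N+3)D$.

Since $H_n(M;\mathbb Z)\neq0$, the Hurewicz theorem gives an integer $m$ with $1\leq m\leq n-1$ and $\pi_m(\Omega_pM)\cong\pi_{m+1}(M)\neq0$. Choose a map $S^m\to\Omega_pM$ that is not null-homotopic. By Lemma~\ref{spheres}, we may assume that all its loops have length at most
$$2(m+1)(6N+4)D\leq20nND.$$
This contradicts Theorem~\ref{LF}(b). Hence $M$ has a closed geodesic of length at most $20nND\leq20nD\,V_n(6D)/v$.
\end{proof}

\end{document}
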